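\documentclass{amsart}
\usepackage{amsfonts,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{coro}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bO}{\overline{\Omega}}

\begin{document}

\title[The fundamental gap in Riemannian manifolds]{The fundamental gap of convex domains in Riemannian manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We study the first two Dirichlet eigenvalues of a convex domain in a Riemannian manifold of any dimension, with no assumption on the sign of the curvature. We prove that $\lambda_2-\lambda_1\geq 3\pi^2/D^2$, where $D$ is the diameter, once the principal curvatures of the boundary exceed a constant determined by bounds for the curvature tensor and its first derivative. The constant $3\pi^2$ is sharp in every Riemannian manifold. We also show that the first eigenfunction of such a domain is strongly log-concave.
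\end{abstract}

\maketitle

\section{Introduction}

Let $\bO$ be a compact connected Riemannian manifold of dimension $n\geq2$, with interior $\Omega$ and smooth nonempty boundary. The main example is the closure of a smooth bounded domain in a Riemannian manifold. Consider the Dirichlet problem
\begin{equation}\label{dirichlet}
\left\{
\begin{array}{ll}
\Delta u+\lambda u=0 & \textrm{in } \Omega,\\
u=0 & \textrm{on } \partial\Omega,
\end{array}\right.
\end{equation}
with eigenvalues $0<\lambda_1<\lambda_2\leq\cdots$. The difference $\lambda_2-\lambda_1$ is called the fundamental gap. We write $D$ for the diameter, measured with curves in $\bO$.

For convex Euclidean domains, van den Berg \cite{vdB} and Yau \cite{Yau} conjectured that $\lambda_2-\lambda_1\geq 3\pi^2/D^2$. Singer, Wong, Yau and Yau \cite{SWYY} obtained the bound $\pi^2/(4D^2)$ from the log-concavity of the first eigenfunction, which is due to Brascamp and Lieb \cite{BL}. Yu and Zhong \cite{YZ} improved it to $\pi^2/D^2$. Andrews and Clutterbuck \cite{AC} proved the conjecture, and Amato, Bucur and Fragal\`a \cite{ABF} later added a remainder term. The bound $3\pi^2/D^2$ also holds for convex domains in the round sphere, by the work of Seto--Wang--Wei \cite{SWW}, He--Wei \cite{HW} and Dai--Seto--Wei \cite{DSW}.

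In other ambient spaces convexity is not enough. In hyperbolic space, log-concavity fails on some convex domains \cite{Shih}, and $D^2(\lambda_2-\lambda_1)$ can be arbitrarily small \cite{BCNSWW}. Khan and Nguyen \cite{KN} showed that the gap degenerates in this way as soon as the manifold has one tangent plane of negative curvature. Positive results are known for certain positively curved surfaces \cite{KNTW,KTW} and in conformally flat geometry, in particular for horoconvex domains in hyperbolic space \cite{KST,KT,WX}. For general metrics there is the estimate of Oden, Sung and Wang \cite{OSW}, which depends on an interior rolling radius and so degenerates on thin domains. This leaves the problem of finding a convexity condition under which the gap theorem holds in an arbitrary Riemannian manifold.

We solve this problem in every dimension and with the Euclidean constant. Suppose that the curvature tensor $R$ satisfies
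\begin{equation}\label{bounds}
|R|\leq K,\qquad |\nabla R|\leq L\qquad\textrm{on } \bO
\end{equation}
for nonnegative constants $K$ and $L$. Let $b$ be the minimum of the principal curvatures of $\partial\Omega$, with the sign that makes a Euclidean ball positively curved.

\begin{theorem}\label{main}
There is a constant $C_n$ depending only on $n$ such that, if $\bO$ satisfies \eqref{bounds} and
\begin{equation}\label{convex}
b>b_0:=C_n\big(K^{1/2}+L^{1/3}\big),
\end{equation}
then
\[
\lambda_2-\lambda_1\geq\frac{3\pi^2}{D^2}.
\]
\end{theorem}

In Euclidean space $b_0=0$, and Theorem \ref{main} is the gap theorem of \cite{AC} for smooth uniformly convex domains. No upper bound on the principal curvatures and no lower bound on the width or the injectivity radius is assumed. To our knowledge, the theorem is new even in hyperbolic space and in complex projective space, and for general metrics in dimension $n\geq3$ no bound of the form $c/D^2$ was known under a convexity condition alone.

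The constant $3\pi^2$ cannot be improved in any Riemannian manifold, however large $C_n$ is taken (Remark \ref{sharp}). The order $K^{1/2}$ in \eqref{convex} is also needed. Geodesic balls in hyperbolic space have $b>1$ and $L=0$, but $D^2(\lambda_2-\lambda_1)\to0$ as the radius grows \cite{NSW}.

The first step of the proof is a concavity estimate.

\begin{theorem}\label{concave}
There is $\theta=\theta(n)>0$ such that, under the assumptions of Theorem \ref{main}, the positive first eigenfunction $u$ satisfies
\[
\nabla^2\log u<-\theta b\,\sqrt{\lambda_1+|\nabla\log u|^2}\;g\qquad\textrm{in }\Omega.
\]
\end{theorem}

\begin{coro}\label{levels}
Under the same assumptions, $u$ has exactly one critical point, and the level sets $\{u=t\}$, $0<t<\max u$, have principal curvatures greater than $\theta b$.
\end{coro}

The method comes from mean curvature flow. Huisken \cite{Hu} extended his convergence theorem to Riemannian manifolds by assuming enough convexity. Liu, Xu and Zhao \cite{LXZ} treated higher codimension by shifting the Euclidean pinching condition of Andrews and Baker \cite{AB} by a constant. They showed that the terms produced by a large shift dominate all ambient curvature terms in the maximum principle. We apply this idea twice. Here the curvature terms grow like $W^2=\lambda_1+|\nabla\log u|^2$, so the shift has to depend on the solution. We shift the log-concavity inequality by a multiple of $W$, and the two-point inequality of \cite{AC} by a multiple of $W^2$.

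\begin{remark}
A gradient-dependent strengthening of log-concavity, with $|\nabla\log u|$ in place of $W$, was studied in hyperbolic space by Wei and Xiao \cite{WX}. The continuity method in Section 3 follows \cite{SWYY}. The two-point operator in Section 5 is that of \cite{AC}, used in elliptic form as in \cite{Ni}. We do not optimize $C_n$, so Theorem \ref{main} does not contain the results for all convex domains in the sphere or all horoconvex domains in hyperbolic space.
\end{remark}

In Section 2 we describe the geometry of $\Omega$ and compute the equations satisfied by $\log u$. In Section 3 we show that the shifted concavity condition is preserved under deformations of the domain, which proves Theorem \ref{concave}. Section 4 converts this into a gradient estimate. In Section 5 we obtain a modulus of concavity for $\log u$. Theorem \ref{main} is proved in Section 6.

\section{Preliminaries}

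Indices run from $1$ to $n$, and repeated indices are summed. We put $R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]}$ and $R_{ikjl}=\langle R(e_i,e_k)e_l,e_j\rangle$. The letters $c$, $C$ and the symbol $O(\cdot)$ refer to positive constants depending only on $n$. We assume throughout that $b>0$ and
\begin{equation}\label{small}
K\leq\eps b^2,\qquad L\leq\eps b^3,
\end{equation}
where $\eps=\eps(n)\in(0,1)$ will be decreased finitely many times. The constants $c$ and $C$ do not depend on $\eps$. Condition \eqref{small} is invariant under scaling of the metric, and it follows from \eqref{convex} with $C_n=\eps^{-1/2}$.

Let $\gamma_s(t)$, $0\leq t\leq1$, be a family of geodesics, and let $\ell$ be the length of $\gamma_0$. Put $J=\partial_s\gamma$ and $V=\nabla_sJ$, and write a prime for $\nabla_t$. The Jacobi equation and its derivative in $s$ give, at $s=0$,
\begin{equation}\label{jacobi}
|J''|\leq CK\ell^2|J|,\qquad
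|V''|\leq C\big(K\ell^2|V|+L\ell^2|J|^2+K\ell|J||J'|\big).
\end{equation}

\begin{lemma}\label{geometry}
Every geodesic in $\bO$ has length less than $10/b$. Any two points of $\bO$ are joined by a unique geodesic, which depends smoothly on them. For $x\in\Omega$, normal coordinates $y$ centered at $x$ are defined on all of $\bO$, and the metric and its Christoffel symbols satisfy
\begin{equation}\label{chart}
|g_{ij}-\delta_{ij}|\leq CK|y|^2\leq C\eps,\qquad |\Gamma_{ij}^k|\leq C\eps b.
\end{equation}
In these coordinates $\bO$ is a Euclidean convex body with principal curvatures at least $b/2$.
\end{lemma}

\begin{proof}
Let $\rho$ be the distance to $\partial\Omega$. Consider a shortest segment from $\partial\Omega$ of length $r$, and a parallel unit normal field $E$ along it. The second variation formula for $(1-t/r)E$ gives $0\leq 1/r+Kr/3-b$. This fails for $r=2/b$, so $\rho<2/b$.

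Let $\gamma$ be a unit speed geodesic in $\Omega$. Take a shortest segment from $\partial\Omega$ to $\gamma(s_0)$, and let $a$ be the component of $\dot\gamma(s_0)$ along it. Vary the segment with one end on $\partial\Omega$ and the other on $\gamma$, so that the normal part of the variation field is parallel. The length $l(s)$ of the varied curves is an upper support function for $\rho(\gamma(s))$, and at $s_0$
\[
\dot l=a,\qquad \ddot l\leq(K\rho-b)(1-a^2)\leq-\frac b2(1-a^2).
\]
Hence $f=e^{-b\rho(\gamma)/2}$ satisfies $\ddot f\geq b^2f/4\geq b^2/(4e)$ in the support sense. As $0<f\leq1$, the length of $\gamma$ is at most $\sqrt{32e}/b<10/b$.

It follows that no geodesic is trapped and, for small $\eps$, that there are no conjugate points. A compact connected manifold with strictly convex boundary and these two properties is called simple. On a simple manifold, geodesics between two points exist, are unique and depend smoothly on their endpoints, and $\exp_x$ is a diffeomorphism onto $\bO$; see \cite[\S3.8]{PSU} and \cite[\S2]{PSUZ}.

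Apply \eqref{jacobi} to $\gamma_s(t)=t(y+sX)$ with $|X|=1$. Here $J(0)=0$, $J'(0)=X$ and $V(0)=V'(0)=0$, while $|J(1)|^2=g_y(X,X)$ and $V(1)=\Gamma_y(X,X)$. This gives the first bound in \eqref{chart} and $|\Gamma|\leq C(K|y|+L|y|^2)\leq C\eps b$.

Finally, the Riemannian and Euclidean Hessians of a defining function $\chi$ differ by $\Gamma_{ij}^k\partial_k\chi$. So passing between the Euclidean metric and a metric satisfying \eqref{chart} changes a lower bound $b'\in[b/2,b]$ for the principal curvatures by at most $C\eps b$.
\end{proof}

From now on $\lambda=\lambda_1$, and $u>0$ is a first eigenfunction. Set
\[
v=\log u,\quad p=\nabla v,\quad S=\nabla^2v,\quad U=\frac{\nabla^2u}{u}=S+p\otimes p,\quad W=\sqrt{\lambda+|p|^2},
\]
and $\cL=\Delta+2\nabla_p$. Equation \eqref{dirichlet} says that
\begin{equation}\label{traces}
\tr S=-W^2,\qquad \tr U=-\lambda.
\end{equation}

\begin{lemma}\label{equations}
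In $\Omega$ we have
\begin{align}
\cL p&=\Ric(p),\qquad \cL W^2=2|S|^2+2\Ric(p,p),\label{Lp}\\
\cL S_{ij}&=-2S_{ik}S_{kj}-2R_{ikjl}U_{kl}+\Ric_{ik}S_{kj}+\Ric_{jk}S_{ki}+O(LW).\label{LS}
\end{align}
\end{lemma}

\begin{proof}
Differentiating $\Delta v+|p|^2=-\lambda$ once and using $\Delta\nabla v=\nabla\Delta v+\Ric(\nabla v)$ gives \eqref{Lp}. Differentiating twice and using
\begin{align*}
\nabla_i\nabla_j\Delta v&=\Delta S_{ij}+2R_{ikjl}S_{kl}-\Ric_{ik}S_{kj}-\Ric_{jk}S_{ki}+O(L|p|),\\
\nabla_i\nabla_j|p|^2&=2S_{ik}S_{kj}+2p_k\nabla_kS_{ij}+2R_{ikjl}p_kp_l
\end{align*}
gives \eqref{LS}.
\end{proof}

It is important that the full curvature tensor enters \eqref{LS} only through $U$. Near the boundary $U$ has order $W$, whereas $S$ and $p\otimes p$ have order $W^2$.

By the Hopf lemma, $W\to\infty$ at $\partial\Omega$. We also need the following boundary behavior.

\begin{lemma}\label{boundary}
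Suppose that the principal curvatures of $\partial\Omega$ exceed $B$. Then $S+BWg<0$ in a neighborhood of $\partial\Omega$. The neighborhood can be chosen uniformly over a compact smooth family of metrics with this property.
\end{lemma}

\begin{proof}
For a unit vector $e$ at $x\in\Omega$,
\[
u\,\big(S(e,e)+BW\big)=\nabla^2u(e,e)-\frac{\langle\nabla u,e\rangle^2}{u}+B\sqrt{\lambda u^2+|\nabla u|^2}.
\]
Let $(x,e)\to(x_0,e_0)$ with $x_0\in\partial\Omega$, and recall that $\nabla u(x_0)\neq0$. If $e_0$ is not tangent to $\partial\Omega$, the right side tends to $-\infty$. If it is tangent, the upper limit is at most $(B-h(e_0,e_0))|\nabla u|<0$, where $h$ is the second fundamental form. The argument applies equally along a convergent sequence of metrics, since the normalized eigenfunctions converge in $C^2(\bO)$.
\end{proof}

\section{A preserved concavity condition}

We show that the inequality $S+BWg<0$ cannot be lost under a deformation, provided that $B$ is large compared with the curvature and small compared with $\sqrt\lambda$. The next lemma estimates the term produced by the shift.

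\begin{lemma}\label{LW}
We have $W\cL W\geq c\,(|U|^2+\lambda W^2)-CKW^2$.
\end{lemma}

\begin{proof}
Choose an orthonormal basis with $p=|p|e_n$, and put $A^2=\sum_{i<n}|Se_i|^2$. Since $\nabla W=Sp/W$, equation \eqref{Lp} gives
\[
W\cL W-\Ric(p,p)=|S|^2-\frac{|Sp|^2}{W^2}=A^2+\frac{\lambda}{W^2}|Se_n|^2.
\]
By \eqref{traces}, $W^2\leq|Se_n|+CA$. As $\lambda\leq W^2$, this yields
\[
\lambda W^2\leq C\Big(A^2+\frac{\lambda}{W^2}|Se_n|^2\Big).
\]
The matrices $U$ and $S$ differ only in the entry $(n,n)$, and $\tr U=-\lambda$. Hence $|U|^2\leq C(A^2+\lambda^2)\leq C(A^2+\lambda W^2)$, and the lemma follows.
\end{proof}

\begin{prop}\label{strict}
There is $C_1=C_1(n)$ with the following property. Suppose that $B>0$ and
\begin{equation}\label{Bcond}
K\leq B^2,\qquad L\leq B^3,\qquad \lambda>C_1B^2.
\end{equation}
If $Q=S+BWg\leq0$ in $\Omega$, then $Q<0$ in $\Omega$.
\end{prop}

\begin{proof}
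Suppose that $Q(e_1,e_1)=0$ for a unit vector $e_1$ at $x_0\in\Omega$. Then $Se_1=-BWe_1$. Put $\hat p=p/W$ and $Y=B\hat p$ at $x_0$. Complete $e_1$ to an orthonormal basis, let $x^i$ be the associated normal coordinates, and extend $e_1$ and $Y$ by parallel transport along radial geodesics. The function $Q(e_1+x^1Y,e_1+x^1Y)$ has a maximum at $x_0$. Hence at $x_0$ we have $\nabla Q_{11}=0$ and
\begin{equation}\label{second}
0\geq\cL S_{11}+B\cL W+4\nabla_1Q(e_1,Y)+2Q(Y,Y).
\end{equation}
The use of such a variation of the null vector goes back to Andrews \cite{An}.

By \eqref{LS} and \eqref{Bcond},
\begin{equation}\label{bad}
\cL S_{11}\geq-2B^2W^2-CB^2|U|-CB^3W.
\end{equation}
We now show that the last two terms of \eqref{second} cancel $-2B^2W^2$. Commuting derivatives and using $\nabla Q_{11}=0$, we get
\[
\nabla_1S(e_1,Y)=\nabla_YS_{11}+O(KBW)=-B^2S(\hat p,\hat p)+O(B^3W).
\]
Also $\nabla_1W=S(e_1,\hat p)=O(BW)$ and $Q(Y,Y)\geq B^2S(\hat p,\hat p)$. Therefore
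\[
4\nabla_1Q(e_1,Y)+2Q(Y,Y)\geq-2B^2S(\hat p,\hat p)-CB^3W.
\]
Since $\lambda\leq\sqrt n\,|U|$ by \eqref{traces},
\[
-S(\hat p,\hat p)=\frac{|p|^4}{W^2}-U(\hat p,\hat p)\geq W^2-2\lambda-|U|\geq W^2-C|U|.
\]
Inserting these estimates, \eqref{bad} and Lemma \ref{LW} into \eqref{second}, we obtain
\[
0\geq cB\frac{|U|^2}{W}+cB\lambda W-CB^2|U|-CB^3W\geq (c\lambda-CB^2)BW,
\]
where the last step is Young's inequality. This contradicts \eqref{Bcond} if $C_1$ is large.
\end{proof}

\begin{proof}[Proof of Theorem \ref{concave}]
Identify $\bO$ with its image in normal coordinates centered at an interior point. We connect $(\Omega,g)$ to a Euclidean ball in two stages.

First take the metrics $g^t_{ij}(y)=g_{ij}(ty)$ on $\bO$, with $t$ decreasing from $1$ to $0$. They satisfy \eqref{bounds} and \eqref{chart}, and $g^0$ is Euclidean. By the last paragraph of the proof of Lemma \ref{geometry}, the principal curvatures of $\partial\Omega$ stay above $b/4$. Then take the Euclidean Minkowski sums $(1-t)\bO+t\,\overline{\mathbb B}_{1/b}$, $0\leq t\leq1$, where $\mathbb B_r$ is the ball of radius $r$ about the origin. They are smooth, and their principal radii are at most $2/b$.

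Pulling back to a fixed manifold, we may regard each stage as a smooth family of metrics. Every domain in these families lies in $\overline{\mathbb B}_{10/b}$, with a metric between $\delta/2$ and $2\delta$. So $\lambda\geq cb^2$ throughout.

On the Euclidean unit ball, the first eigenfunction is $\prod_{k\geq1}(1-j_1^2|y|^2/j_k^2)$, where the $j_k$ are the positive zeros of the Bessel function $J_{n/2-1}$. Thus $S<0$ there, and Lemma \ref{boundary} gives $S\leq-c_0Wg$ for some $c_0=c_0(n)>0$. By scaling, $S\leq-c_0bWg$ on $\mathbb B_{1/b}$.

Fix $\theta<\min\{c_0,1/4\}$ so small that $\lambda>C_1\theta^2b^2$ along the whole deformation. Put $B=\theta b$ and require $\eps\leq\theta^3$. Then \eqref{Bcond} holds throughout. The set of parameters for which $S+BWg<0$ in the interior contains the ball. It is open by Lemma \ref{boundary} and closed by Proposition \ref{strict}. Hence it contains $(\Omega,g)$.
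\end{proof}

\begin{proof}[Proof of Corollary \ref{levels}]
Any two points of $\Omega$ are joined by a geodesic along which $v$ is strictly concave, so the maximum is the only critical point. The second fundamental form of a regular level set is the restriction of $-S/|p|$, which exceeds $\theta b\,g$.
\end{proof}

In the rest of the paper $B=\theta b$. Since $S<0$, \eqref{traces} gives
\begin{equation}\label{Ssize}
W^2/\sqrt n\leq|S|\leq W^2.
\end{equation}

\section{The gradient estimate of the first eigenfunction}

For distinct $x,y\in\Omega$, let $d=d(x,y)$. Let $T_x$ and $T_y$ be the unit tangent vectors, at the two ends, of the geodesic from $x$ to $y$. Define
\[
Z(x,y)=\langle p(y),T_y\rangle-\langle p(x),T_x\rangle,\qquad G(x,y)=W(x)^2+W(y)^2.
\]
Both functions are smooth and symmetric. The following estimate keeps the maximum principle of the next section away from the boundary.

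\begin{theorem}\label{gradient}
We have $Z<0$ and $B^2d^2G\leq CZ^2$.
\end{theorem}

\begin{proof}
Integrating Theorem \ref{concave} along the geodesic gives $-Z\geq Bd\sqrt\lambda$. By symmetry, it remains to prove that $-Z\geq cBd\,|p(y)|$.

Use normal coordinates centered at $x$, so that $|y|=d$. For $a\in\mathbb R^n$ with $|a|\leq Bd^2/128$, consider the curve
\[
\sigma_a(t)=ty+t^2(t-1)a,\qquad 0\leq t\leq1.
\]
Since $Bd\leq10$, we have $d/2\leq|\dot\sigma_a|\leq3d/2$ and $|\ddot\sigma_a|\leq4|a|$ in the Euclidean norm. Suppose that $\sigma_a$ lies in $\Omega$. By \eqref{chart}, if $\eps/\theta$ is small, then
\[
|\nabla_t\dot\sigma_a|_g\leq8|a|+C\eps bd^2\leq \frac{Bd^2}{8}\leq B|\dot\sigma_a|_g^2.
\]
So Theorem \ref{concave} shows that $v\circ\sigma_a$ is concave. In particular, $\sigma_a$ lies in the compact set $\{v\geq\min(v(x),v(y))\}\subset\Omega$. The set of $a$ for which $\sigma_a$ lies in $\Omega$ is therefore both open and closed in the ball $|a|\leq Bd^2/128$. It contains $0$, so it is the whole ball.

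Now $\dot\sigma_a(0)=y$ and $\dot\sigma_a(1)=y+a$. Concavity gives
\[
Z\,d+\langle p(y),a\rangle_g\leq0.
\]
Maximizing over $a$ completes the proof.
\end{proof}

\section{A modulus of concavity for the first eigenfunction}

In this section and the next we scale the metric so that $1/2\leq D<1$. Then $b\leq20$ by Lemma \ref{geometry}. Put $\mu=20\eps b^2$, so that
\begin{equation}\label{mu}
K\leq\mu,\qquad L\leq\mu,\qquad \mu\leq C\eps,\qquad \mu/B^2\leq C\eps.
\end{equation}
In normal coordinates $\Omega$ lies in the unit ball, so $G\geq2\lambda\geq c$. For $0\leq d<1$ define
\[
\psi(d)=2\pi\tan\frac{\pi d}{2},\qquad \omega(d)=\mu d(1-d^2).
\]
We shall use the elementary relations
\begin{equation}\label{psi}
2\psi''=\psi\psi',\quad d\leq\psi\leq\frac{Cd}{1-d},\quad \psi'\leq\frac{C}{(1-d)^2},\quad \psi\psi'\geq\frac{cd}{(1-d)^3},
\end{equation}
\begin{equation}\label{omega}
\mu d(1-d)\leq\omega\leq2\mu d(1-d),\qquad |\omega'|\leq2\mu,\qquad |\omega''|\leq6\mu d.
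\end{equation}
The Euclidean estimate of \cite{AC} is $|Z|\geq\psi$. We obtain it with a small loss, together with a gain proportional to $\lambda$.

\begin{theorem}\label{modulus}
There is $C_2=C_2(n)$ such that, for all distinct $x,y\in\Omega$,
\[
|Z|\geq\min\big\{4\psi(d),\ (1-C_2\mu)\psi(d)+2\lambda\,\omega(d)\big\}.
\]
\end{theorem}

We first set up the two-point operator. Fix distinct $x,y\in\Omega$ and a parallel orthonormal frame $e_1,\dots,e_n$ along the geodesic from $x$ to $y$, with $e_1$ its tangent vector. Use the frame to identify both tangent spaces with $\mathbb R^n$, and write $\perp$ for the projection onto $e_1^\perp$. Put
\[
\xi=p(x),\qquad \eta=p(y),\qquad q=(\eta-\xi)^\perp,\qquad I=S_y(\eta,e_1)-S_x(\xi,e_1),
\]
so that $\eta-\xi=Ze_1+q$. On $\Omega\times\Omega$, let $\cD$ be the derivative in the direction $(\xi,\eta)$, and define
\[
\cP f=\sum_{i}\nabla^2f(E_i,E_i)+2\cD f,\qquad E_1=(-e_1,e_1),\quad E_i=(e_i,e_i)\ \ (i\geq2).
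\]
At a local maximum of $f$ we have $\cD f=0$ and $\cP f\leq0$. On a function of $x$ alone, or of $y$ alone, $\cP$ acts as $\cL$. The derivative of $d$ is $2$ in the direction $E_1$ and $0$ in the other directions $E_i$, and the derivative of $G$ in the direction $E_1$ is $2I$. Hence, for a function $f$ of $d$,
\begin{equation}\label{chain}
\cP f=4f''+f'\,\cP d,\qquad \cP(fG)=f\,\cP G+G\,\cP f+8f'I.
\end{equation}

\begin{lemma}\label{variations}
We have $\cD d=Z$ and
\begin{align}
\cP d&=2Z+O(\mu d),\label{Pd}\\
\cD Z&=I+|q|^2/d+O(\mu dG),\label{DZ}\\
\cP Z&=2|q|^2/d+O\big(\mu dG+\mu|q|+\mu|Z|\big).\label{PZ}
\end{align}
\end{lemma}

\begin{proof}
The first identity is the first variation formula. Move $x$ and $y$ along geodesics with initial velocities $X$ and $Y$, and let $\gamma_s(t)$, $0\leq t\leq1$, be the geodesics joining them. In the notation of \eqref{jacobi}, $J(0)=X$, $J(1)=Y$ and $V(0)=V(1)=0$. Hence $|J|\leq C(|X|+|Y|)$ and
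\[
J'=Y-X+O\big(\mu d^2(|X|+|Y|)\big).
\]
The unit tangent vector $T=\partial_t\gamma/d$ therefore satisfies, at both ends,
\begin{equation}\label{dT}
\nabla_sT=\frac{(J')^\perp}{d}=\frac{(Y-X)^\perp}{d}+O\big(\mu d(|X|+|Y|)\big).
\end{equation}
Taking $(X,Y)=(\xi,\eta)$ gives \eqref{DZ}.

In the direction $E_1$, the vectors $T_x$ and $T_y$ are parallel and $d$ is affine. Now let $X=Y=e_i$ with $i\geq2$. Then $\partial_sd=0$ and $J'=O(\mu d^2)$, and \eqref{jacobi} gives $V'=O(\mu d^2)$. Thus
\[
\nabla_s^2\partial_t\gamma=V'+R(J,\partial_t\gamma)J=O(\mu d).
\]
Differentiating $d^2=|\partial_t\gamma|^2$ twice, we find $\partial_s^2d=O(\mu d)$. This proves \eqref{Pd}. Moreover, at both ends,
\[
\nabla_s^2T=R(e_i,e_1)e_i-\frac{\partial_s^2d}{d}\,e_1+O(\mu d).
\]
In the parallel frame, the curvature tensors at $x$ and $y$ differ by $O(Ld)$. So there is a vector $\Xi_i=O(\mu)$ such that $\nabla_s^2T_x$ and $\nabla_s^2T_y$ both equal $\Xi_i+O(\mu d)$.

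We now expand $\cP Z$ by the product rule. The terms in which only $p$ is differentiated add up, by \eqref{Lp}, to
\[
\Ric_y(\eta,e_1)-\Ric_x(\xi,e_1)=O\big(\mu|\eta-\xi|+\mu d\sqrt G\big).
\]
The terms with two derivatives on $T$ obey the same bound, by the preceding paragraph. The terms with one derivative on each factor are $O(\mu dG)$, by \eqref{dT} and \eqref{Ssize}. The terms of $2\cD Z$ in which $T$ is differentiated give $2|q|^2/d+O(\mu dG)$. Since $G\geq c$, this proves \eqref{PZ}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{modulus}]
Let $\mathcal K$ be the set of pairs of distinct points of $\Omega$ with $|Z|\leq4\psi(d)$. By Theorem \ref{gradient} and \eqref{mu}--\eqref{omega}, on $\mathcal K$ we have
\begin{equation}\label{half}
\omega G\leq C\frac{\mu}{B^2}\,\frac{1-d}{d}\,Z^2\leq C\eps|Z|\leq\frac12|Z|.
\end{equation}
Fix $\delta>0$ and consider on $\mathcal K$ the positive function
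\[
\Theta=\frac{|Z|-\omega G+\delta}{\psi}.
\]
We claim that $\Theta\geq1-C_2\mu$, with $C_2$ independent of $\delta$. The theorem then follows by letting $\delta\to0$, since $G\geq2\lambda$.

We may assume that $\mathcal K$ is nonempty and $\tau=\inf_{\mathcal K}\Theta<1$. Where $\Theta\leq1$, \eqref{half} gives $\psi\geq\delta$ and $|Z|\leq2\psi(D)$. So $d$ is bounded below there, and $G$ is bounded above by Theorem \ref{gradient}. Since $W\to\infty$ at $\partial\Omega$, the infimum is attained at a pair $(x,y)$ of distinct points of $\Omega$. In particular $\tau>0$. At this pair, \eqref{half} gives
\begin{equation}\label{Ztau}
|Z|\leq2\tau\psi.
\end{equation}
Thus $(x,y)$ is an interior point of $\mathcal K$, and
\[
\Phi=Z+\tau\psi(d)+\omega(d)G-\delta
\]
has a local maximum there, with value $0$.

We estimate $\cP\Phi$ at $(x,y)$ term by term. Put
\[
\Sigma=|S_x|^2+|S_y|^2,\qquad \mathcal E=\frac{\mu dG}{1-d}.
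\]
By \eqref{PZ}, \eqref{Ztau} and $G\geq c$,
\begin{equation}\label{term1}
\cP Z\geq\frac{2|q|^2}{d}-C\mu|q|-C\mathcal E.
\end{equation}
By \eqref{chain}, \eqref{Pd} and \eqref{psi}, we have $\cP\psi=\psi'(2\psi+2Z+O(\mu d))$. Since $Z\geq-\tau\psi-\omega G$ and $\omega\psi'G\leq C\mathcal E$,
\begin{equation}\label{term2}
\cP(\tau\psi)\geq\tau(2-2\tau-C\mu)\psi\psi'-C\mathcal E.
\end{equation}
Next, \eqref{Lp} gives $\cP G\geq2\Sigma-C\mu G$, while \eqref{omega}, \eqref{Pd} and \eqref{Ztau} give $|\cP\omega|\leq C\mu d/(1-d)$. Hence
\begin{equation}\label{term3}
\cP(\omega G)\geq2\omega\Sigma+8\omega'I-C\mathcal E.
\end{equation}

We claim that
\begin{equation}\label{cross}
8\omega'I\geq-\omega\Sigma-\frac{|q|^2}{d}-C\mathcal E.
\end{equation}
If $d\geq1/2$, this follows from $|I|\leq\sqrt{\Sigma G}$, because
\[
|8\omega'I|\leq\omega\Sigma+\frac{C\mu^2G}{\omega}\leq\omega\Sigma+C\mathcal E.
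\]
If $d<1/2$, then $0<\omega'\leq\mu$, and we use $\cD\Phi=0$. By Lemma \ref{variations}, this equation reads
\[
I=-\frac{|q|^2}{d}-(\tau\psi'+\omega'G)Z-2\omega\big(S_x(\xi,\xi)+S_y(\eta,\eta)\big)+O(\mu dG).
\]
The second and third terms on the right are nonnegative, since $Z<0$ and $S<0$. So \eqref{cross} holds as soon as $8\mu\leq1$.

Add \eqref{term1}--\eqref{term3} and apply \eqref{cross}. We have $|q|^2/d-C\mu|q|\geq-C\mu^2d\geq-C\mathcal E$, and $\Sigma\geq G^2/(2n)$ by \eqref{Ssize}. Therefore $\cP\Phi\leq0$ implies
\begin{equation}\label{final}
\tau(2-2\tau-C'\mu)\psi\psi'+\frac{\omega G^2}{2n}\leq C\mathcal E
\end{equation}
for some $C'=C'(n)$.

If $1-\tau\leq C'\mu$, we are done. Otherwise put $m=(1-d)^2G$ and multiply \eqref{final} by $(1-d)^3/d$. By \eqref{psi} and \eqref{omega},
\[
c\,\tau(1-\tau)+\frac{\mu m^2}{2n}\leq C\mu m.
\]
Hence $m\leq C$ and $\tau(1-\tau)\leq C\mu m$. On the other hand, Theorem \ref{gradient} and \eqref{Ztau} give $m\leq C\tau^2/B^2$. With \eqref{mu} this yields $1-\tau\leq C\eps\tau$, so $\tau\geq1/2$ for small $\eps$. Then $1-\tau\leq C\mu m\leq C\mu$, which proves the claim.
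\end{proof}

\section{The lower bound for the gap}

We keep the normalization of Section 5. When $\lambda$ is large, the gain in Theorem \ref{modulus} outweighs the loss. When $\lambda$ is bounded, we can compare directly with a Euclidean domain.

\begin{prop}\label{thin}
There is $\Lambda=\Lambda(n)$ such that, if $\lambda\geq\Lambda$ and $\eps$ is small, then $\lambda_2-\lambda_1\geq3\pi^2$.
\end{prop}

\begin{proof}
Suppose that $\lambda\geq\Lambda$ and $\mu\Lambda\leq1$. Then $2\Lambda\omega\leq2\psi$, so Theorem \ref{modulus} and \eqref{Pd} give
\begin{equation}\label{drift}
-\cP d\geq2(1-C_3\mu)\psi+4\Lambda\omega,
\end{equation}
where $C_3=C_3(n)$ does not depend on $\Lambda$. We fix $\Lambda=6\pi^2C_3$ and decrease $\eps$ so that $\mu\Lambda\leq1$. Put
\[
\sigma=2C_3\mu\leq1,\qquad z=\sin\frac{\pi d}{2},\qquad \phi(d)=z+\sigma z^3.
\]
Then $\phi'>0$ on $[0,1)$, and direct computation gives
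\[
-4\phi''+2\psi\phi'=3\pi^2\phi+6\pi^2\sigma z(2z^2-1),\qquad 2\psi\phi'\leq8\pi^2z.
\]
Since $\pi d/2\geq z$ and $1-d^2\geq\cos(\pi d/2)$, we also have $\omega\phi'\geq\mu z(1-z^2)$. By \eqref{chain} and \eqref{drift},
\begin{equation}\label{super}
\begin{split}
-\cP\phi-3\pi^2\phi&\geq z\big[6\pi^2\sigma(2z^2-1)-8\pi^2C_3\mu+4\Lambda\mu(1-z^2)\big]\\
&=4\pi^2C_3\mu z\geq0.
\end{split}
\end{equation}

Let $u_2$ be a second eigenfunction and $w=u_2/u$. The function $w$ is nonconstant, extends smoothly to $\bO$, and satisfies
\[
\cL w=-(\lambda_2-\lambda_1)w\ \ \textrm{in }\Omega,\qquad \partial_\nu w=0\ \ \textrm{on }\partial\Omega,
\]
where $\nu$ is the outer normal; see \cite{SWYY}. Fix $\beta\in(0,1)$. The quotient $(w(y)-w(x))/\phi(d)^\beta$ tends to $0$ at the diagonal. So it attains a maximum $M>0$ at a pair of distinct points $x,y\in\bO$, and
\[
\Psi=w(y)-w(x)-M\phi(d)^\beta
\]
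has maximum $0$ there.

Suppose that $y\in\partial\Omega$. By strict convexity, the geodesic from $x$ meets the boundary transversally, so $\langle T_y,\nu\rangle>0$. Moving $y$ inward then increases $\Psi$ to first order, which is impossible. The same applies to $x$, so both points are interior. By \eqref{super} and $\beta<1$,
\[
\cP\phi^\beta\leq\beta\phi^{\beta-1}\cP\phi\leq-3\pi^2\beta\phi^\beta.
\]
Hence
\[
0\geq\cP\Psi\geq M\phi^\beta\big(3\pi^2\beta-(\lambda_2-\lambda_1)\big).
\]
Letting $\beta\to1$ finishes the proof.
\end{proof}

For the remaining case we use the following Euclidean result.

\begin{theorem}[Amato--Bucur--Fragal\`a \cite{ABF}]\label{ABFthm}
For $n\geq2$ there is $\bar c=\bar c(n)>0$ such that the Dirichlet eigenvalues of every bounded convex domain in $\mathbb R^n$, of diameter $\hat D$ and minimal width $\hat w$, satisfy
\[
\hat\lambda_2-\hat\lambda_1\geq\frac{3\pi^2}{\hat D^2}+\bar c\,\frac{\hat w^6}{\hat D^8}.
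\]
\end{theorem}

\begin{prop}\label{thick}
If $\lambda\leq\Lambda$ and $\eps$ is small, then $\lambda_2-\lambda_1\geq3\pi^2$.
\end{prop}

\begin{proof}
By Lemma \ref{geometry}, normal coordinates identify $\Omega$ with a Euclidean convex domain on which $|g_{ij}-\delta_{ij}|\leq C\mu$. We mark its Euclidean quantities with a hat. Comparing lengths and Rayleigh quotients gives
\[
\hat D\leq1+C\mu,\qquad (1-C\mu)\hat\lambda_k\leq\lambda_k\leq(1+C\mu)\hat\lambda_k.
\]
In particular $\hat\lambda_1\leq2\Lambda$. The domain lies in a slab of width $\hat w$, so $\hat w^2\geq\pi^2/\hat\lambda_1\geq\pi^2/(2\Lambda)$. Since $\Lambda$ depends only on $n$, Theorem \ref{ABFthm} gives $\hat\lambda_2\geq\hat\lambda_1+3\pi^2+c-C\mu$. Therefore
\[
\lambda_2-\lambda_1\geq(1-C\mu)\hat\lambda_2-(1+C\mu)\hat\lambda_1\geq3\pi^2+c-C\mu.
\]
By \eqref{mu}, the right side is at least $3\pi^2$ for small $\eps$.
\end{proof}

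\begin{proof}[Proof of Theorem \ref{main}]
Fix $\eps=\eps(n)$ small enough for all the preceding steps, and put $C_n=\eps^{-1/2}$. Given $r\in[1/2,1)$, scale the metric so that $D=r$. Propositions \ref{thin} and \ref{thick} give $D^2(\lambda_2-\lambda_1)\geq3\pi^2r^2$. The left side is invariant under scaling, so we may let $r\to1$.
\end{proof}

\begin{remark}\label{sharp}
For the Euclidean boxes $[0,1]\times[0,a]^{n-1}$, the quantity $D^2(\lambda_2-\lambda_1)$ tends to $3\pi^2$ as $a\to0$. Approximating a box from inside and outside, we obtain smooth uniformly convex bodies $\Omega_0$ for which this quantity is as close to $3\pi^2$ as we like. Now let $x$ be a point of any Riemannian $n$-manifold, and consider $\exp_x(r\Omega_0)$ as $r\to0$. Its principal curvatures tend to infinity, so \eqref{convex} eventually holds, while $D^2(\lambda_2-\lambda_1)$ tends to its value for $\Omega_0$. Thus the constant in Theorem \ref{main} is optimal in every Riemannian manifold.
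\end{remark}

\begin{thebibliography}{99}

\bibitem{ABF} V. Amato, D. Bucur and I. Fragal\`a: \textit{The geometric size of the fundamental gap}, arXiv:2407.01341.

\bibitem{An} B. Andrews: \textit{Pinching estimates and motion of hypersurfaces by curvature functions}, J. Reine Angew. Math. \textbf{608}(2007), 17-33.

\bibitem{AB} B. Andrews and C. Baker: \textit{Mean curvature flow of pinched submanifolds to spheres}, J. Differential Geom. \textbf{85}(2010), 357-395.

\bibitem{AC} B. Andrews and J. Clutterbuck: \textit{Proof of the fundamental gap conjecture}, J. Amer. Math. Soc. \textbf{24}(2011), 899-916.

\bibitem{vdB} M. van den Berg: \textit{On condensation in the free-boson gas and the spectrum of the Laplacian}, J. Statist. Phys. \textbf{31}(1983), 623-637.

\bibitem{BCNSWW} T. Bourni, J. Clutterbuck, X. H. Nguyen, A. Stancu, G. Wei and V.-M. Wheeler: \textit{The vanishing of the fundamental gap of convex domains in $\mathbb H^n$}, Ann. Henri Poincar\'e \textbf{23}(2022), 595-614.

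\bibitem{BL} H. J. Brascamp and E. H. Lieb: \textit{On extensions of the Brunn-Minkowski and Pr\'ekopa-Leindler theorems, including inequalities for log concave functions, and with an application to the diffusion equation}, J. Funct. Anal. \textbf{22}(1976), 366-389.

\bibitem{DSW} X. Dai, S. Seto and G. Wei: \textit{Fundamental gap estimate for convex domains on sphere -- the case $n=2$}, Comm. Anal. Geom. \textbf{29}(2021), 1095-1125.

\bibitem{HW} C. He and G. Wei: \textit{Fundamental gap of convex domains in the spheres}, with an appendix by Q. S. Zhang, Amer. J. Math. \textbf{142}(2020), 1161-1191.

\bibitem{Hu} G. Huisken: \textit{Contracting convex hypersurfaces in Riemannian manifolds by their mean curvature}, Invent. Math. \textbf{84}(1986), 463-480.

\bibitem{KN} G. Khan and X. H. Nguyen: \textit{Negative curvature constricts the fundamental gap of convex domains}, Ann. Henri Poincar\'e \textbf{25}(2024).

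\bibitem{KNTW} G. Khan, X. H. Nguyen, M. Tuerkoen and G. Wei: \textit{Log-concavity and fundamental gaps on surfaces of positive curvature}, arXiv preprint, 2022.

\bibitem{KST} G. Khan, S. Saha and M. Tuerkoen: \textit{Concavity properties of solutions of elliptic equations under conformal deformations}, arXiv preprint, 2024.

\bibitem{KT} G. Khan and M. Tuerkoen: \textit{Spectral gap estimates on conformally flat manifolds}, arXiv preprint, 2024.

\bibitem{KTW} G. Khan, M. Tuerkoen and G. Wei: \textit{Modulus of concavity and fundamental gap estimates on surfaces}, arXiv preprint, 2023.

\bibitem{LXZ} K. F. Liu, H. W. Xu and E. T. Zhao: \textit{Mean curvature flow of higher codimension in Riemannian manifolds}, arXiv:1204.0107.

\bibitem{NSW} X. H. Nguyen, A. Stancu and G. Wei: \textit{The fundamental gap of horoconvex domains in $\mathbb H^n$}, Int. Math. Res. Not. (2022), 16035-16045.

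\bibitem{Ni} L. Ni: \textit{Estimates on the modulus of expansion for vector fields solving nonlinear equations}, J. Math. Pures Appl. \textbf{99}(2013), 1-16.

\bibitem{OSW} K. Oden, C.-J. Sung and J. Wang: \textit{Spectral gap estimates on compact manifolds}, Trans. Amer. Math. Soc. \textbf{351}(1999), 3533-3548.

\bibitem{PSU} G. P. Paternain, M. Salo and G. Uhlmann: Geometric inverse problems, with emphasis on two dimensions, Cambridge University Press, 2023.

\bibitem{PSUZ} G. P. Paternain, M. Salo, G. Uhlmann and H. Zhou: \textit{The geodesic X-ray transform with matrix weights}, Amer. J. Math. \textbf{141}(2019), 1707-1750.

\bibitem{SWW} S. Seto, L. Wang and G. Wei: \textit{Sharp fundamental gap estimate on convex domains of sphere}, J. Differential Geom. \textbf{112}(2019), 347-389.

\bibitem{Shih} Y. Shih: \textit{A counterexample to the convexity property of the first eigenfunction on a convex domain of negative curvature}, Comm. Partial Differential Equations \textbf{14}(1989), 867-876.

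\bibitem{SWYY} I. M. Singer, B. Wong, S.-T. Yau and S. S.-T. Yau: \textit{An estimate of the gap of the first two eigenvalues in the Schr\"odinger operator}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{12}(1985), 319-333.

\bibitem{WX} G. Wei and L. Xiao: \textit{Super log-concavity of the first eigenfunctions for horo-convex domains in hyperbolic space}, arXiv preprint, 2025.

\bibitem{Yau} S.-T. Yau: Nonlinear analysis in geometry, Monographies de L'Enseignement Math\'ematique 33, Geneva, 1986.

\bibitem{YZ} Q. H. Yu and J. Q. Zhong: \textit{Lower bounds of the gap between the first and second eigenvalues of the Schr\"odinger operator}, Trans. Amer. Math. Soc. \textbf{294}(1986), 341-349.

\end{thebibliography}

\end{document}
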